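\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\g{{\mathfrak g}}
\def\z{{\mathfrak z}}
\def\bk{{\mathbf k}}
\def\ba{{\mathbf a}}
\def\cG{{\mathcal G}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\def\cZ{{\mathcal Z}}
\def\cL{{\mathcal L}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

\title{Lipschitz conjugacies to nilflows and unipotent affine maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A unipotent affine map $T$ of a compact nilmanifold, such as a skew-shift or a nilrotation, has a rotation vector $\alpha$. When $\alpha$ is Diophantine, we prove that every bi-Lipschitz conjugacy from $T$ to a $C^\infty$ diffeomorphism is $C^\infty$. When it is not, conjugacies of every finite regularity occur. The positive result also holds for Diophantine nilflows.

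No assumption is made on the step, on the dimension, or on closeness to the model. Thus the rigidity conjectured by Fayad, Forni and Kanigowski for continuous conjugacies in step two holds, in every step, for bi-Lipschitz conjugacies.
\end{abstract}

{\footnotesize
\noindent\emph{Key words}: smooth rigidity, nilflows, skew-shifts, parabolic dynamics, Diophantine vectors.

\noindent\emph{Mathematics Subject Classification}: 37C15, 37C05, 37A17, 22E25.\par}

\section{Introduction}

\textbf{Conventions and vocabulary.} Throughout, $G$ is a connected, simply connected nilpotent Lie group of dimension $d$, $\Gamma$ is a lattice, and $X=G/\Gamma$ carries its Haar probability measure. We identify $G$ with its Lie algebra $\g$. The product is written $v*w$, the inverse $-v$, and the action on $X$ is $v\cdot x$. A \emph{unipotent affine map} is a map
$$T(v\Gamma)=(a*Bv)\Gamma,$$
where $a\in\g$ and $B$ is an automorphism with $B\Gamma=\Gamma$ and $B-I$ nilpotent. A \emph{conjugacy} from $T$ to a diffeomorphism $f$ of a closed manifold $M$ is a homeomorphism $h:X\to M$ with $fh=hT$. \emph{Smooth} means $C^\infty$.

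\subsection{Motivation and results}

The study of a conjugacy between an algebraic system and a smooth one usually has two parts. One first asks whether the conjugacy is bi-Lipschitz or $C^1$. One then asks whether such first-order control forces it to be smooth. We call the second question the \emph{bootstrap problem}. For circle rotations, both questions are answered by the following result.

\begin{theorem}[Herman \cite{He}, Yoccoz \cite{Yo}]
A conjugacy from a Diophantine rotation to a smooth circle diffeomorphism is smooth.
\end{theorem}

For hyperbolic systems the bootstrap can fail \cite{Ll}, but it holds under an irreducibility assumption.

\begin{theorem}[Kalinin--Sadovskaya--Wang \cite{KSW}]
A $C^1$ conjugacy between a very weakly irreducible hyperbolic toral automorphism and a smooth diffeomorphism is smooth.
\end{theorem}

Much less is known for parabolic systems, whose derivatives grow polynomially. The basic examples are the skew-shifts
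$$(x_1,\dots,x_d)\mapsto(x_1+\alpha,\,x_2+x_1,\,\dots,\,x_d+x_{d-1})$$
and the nilflows. Rigidity is known in some classes where the conjugacy equation reduces to a linear one.

\begin{theorem}[Forni--Kanigowski \cite{FK}]
A conjugacy between a Diophantine Heisenberg nilflow and one of its smooth time changes is smooth.
\end{theorem}

Forni and Kanigowski conjecture, as does Fayad, that any conjugacy from a Diophantine nilflow of step two to a smooth flow is smooth \cite{FK}. They regard higher step as out of reach: there the cohomological equation lacks tame estimates, and no renormalization scheme is known. The existing nonlinear results are perturbative. They concern commuting parabolic maps \cite{DFS}, and area-preserving maps close in a high $C^k$ norm to the skew-shift of $\T^2$ \cite{TL}. To our knowledge, for a general nilflow no finite degree of differentiability of the conjugacy was known to imply smoothness.

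We solve the bootstrap problem for all unipotent affine maps. Set
$$\g_1=\g,\qquad \g_{i+1}=[\g,\g_i]+(B-I)\g_i .$$
These ideals are rational and $B$-invariant. They decrease to $0$, because $B$ is unipotent on each quotient of the lower central series. The \emph{step} of $T$ is the largest $r$ with $\g_r\ne0$. The quotient of $X$ by $\g_2$ is a torus $\T^\ell$, on which $T$ induces the translation by some $\alpha$. We say that $T$ is \emph{Diophantine} if, for some $c,\tau>0$,
$$\dist(\bk\cdot\alpha,\Z)\ge c|\bk|^{-\tau}\qquad\text{for all }\bk\in\Z^\ell\setminus\{0\}.$$

\begin{main}\label{t:A}
Let $T$ be a unipotent affine map which is not Diophantine, and let $q\ge1$ be an integer. There is a diffeomorphism $h$ of $X$, of class $C^q$ but not $C^{q+1}$, such that $hTh^{-1}$ is smooth.
\end{main}

This is a routine construction. Our main result is the converse.

\begin{main}\label{t:B}
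Let $T$ be a Diophantine unipotent affine map. Every bi-Lipschitz conjugacy from $T$ to a smooth diffeomorphism is a smooth diffeomorphism.
\end{main}

A nilflow $x\mapsto (sv_0)\cdot x$ is \emph{Diophantine} if the projection $\omega$ of $v_0$ to $\g/[\g,\g]=\R^\ell$ satisfies $|\bk\cdot\omega|\ge c|\bk|^{-\tau}$ for all $\bk\in\Z^\ell\setminus\{0\}$.

\begin{main}\label{t:C}
Every bi-Lipschitz conjugacy from a Diophantine nilflow, of any step, to a smooth flow is a smooth diffeomorphism.
\end{main}

\begin{remark}
We do not address the first of the two questions above. In particular, we do not decide the conjecture of \cite{FK} for conjugacies that are only continuous, nor its analogue for translations \cite[Question 1]{FKr}.
\end{remark}

\subsection{Relation with circle diffeomorphisms}

Yoccoz's bootstrap \cite{Yo} bounds the $k$-th derivatives of suitable iterates by a power of the time whose exponent does not depend on $k$. Interpolation then makes each fixed derivative almost bounded. For flows in dimension one, Eynard-Bontemps \cite{EB} derived such a bound from first-order control alone, with no arithmetic condition. We use this principle, but two new difficulties appear when $r\ge2$.

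\paragraph{Growth of the iterates.} The bound is false in general: if $Df^n$ has size $n$, then $D^kf^n$ typically has size $n^k$. We prove it instead for the derivatives of the \emph{submanifold} formed by the orbit segments $(f^np)_{|n|\le N}$. This amounts to parametrizing Bowen balls, in the spirit of Yomdin \cite{Ym}. We then fit an orbit of $T$ to each orbit segment of $f$ by least squares, which generalizes Herman's averages $\frac1N\sum(f^n-n\alpha)$. The result is a family of smooth approximations of $h$.

\paragraph{Thin directions.} For the skew-shift of $\T^2$, a Bowen ball is a vertical strip of width $1/N$. The approximations only show that $h$ is smooth along vertical circles. To go further, we show that the part of the error which is not invariant under vertical translations can be made smaller than any power of $N$. The reason is that the shear carries this part to frequencies controlled by the approximation at a longer time. It follows that the vertical circle action is smooth on $M$, and we can pass to the quotient.\medskip

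Theorems \ref{t:B} and \ref{t:C} are proved in Section \ref{s:dioph}, and Theorem \ref{t:A} in Section \ref{s:liouv}.

\subsection{Formulae and notation}

\subsubsection{The central torus}

We refer to \cite[Chapter 5]{CG} for rational subgroups and their quotients. Let $A=\Ad(a)B$. Then
$$T(v\cdot x)=Av\cdot Tx,\qquad (A-I)\g_i\subset\g_{i+1}.$$
The ideal $\z=\g_r$ is central and fixed pointwise by $A$. With $\Lambda=\z\cap\Gamma$, the torus $Z=\z/\Lambda$ acts freely on $X$ and commutes with $T$. If $r\ge2$, then $T$ induces on $X/Z$ a unipotent affine map of step $r-1$ with the same $\alpha$.

A vector-valued map $w$ on $X$ has Fourier components $w_\eta$ along $Z$, indexed by the dual lattice $\Lambda^*$. The map $w_\eta$ is \emph{of mode $\eta$}, meaning that $w_\eta(z\cdot x)=e^{2\pi i\eta(z)}w_\eta(x)$. We normalize $|\eta|\ge1$ for $\eta\neq0$, and write $\bar w=w_0$ and $\tilde w=w-\bar w$.

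For $w,\theta:X\to\g$, let
$$[w](x)=w(x)\cdot x,\qquad \theta\bullet w=(\theta\circ[w])*w,\qquad\text{so that}\quad [\theta\bullet w]=[\theta]\circ[w].$$
The derivative along the flow $x\mapsto sv\cdot x$ is denoted by $\partial_v$.

\subsubsection{Norms}

Fix a Euclidean norm on $\g$ with $|[v,w]|\le|v||w|$. For $N\ge1$, let
$$|v|_N=\max_{|n|\le N}|A^nv|.$$
Clearly $|A^nv|_N\le|v|_{N+|n|}$, and $|z|_N=|z|$ on $\z$. The map $n\mapsto A^nv$ is a polynomial of degree less than $d$. Lagrange interpolation therefore gives, for $N\le N'$,
\begin{gather}
|v|_N\le CN^d|v|,\qquad |v|_{N'}\le C(N'/N)^d|v|_N,\label{e:growth}\\
|v|_N\le C\max_{-N\le n\le0}|A^nv|,\qquad |v|_N^2\le\frac CN\sum_{|n|\le N}|A^nv|^2.\label{e:window}
\end{gather}
Here and below, constants $c,C>0$ never depend on the times $N,N'$ or on base points. The sign $\asymp$ means equality up to such constants.

Since $A$ is an automorphism, $|[v,w]|_N\le|v|_N|w|_N$. Hence the polynomial law $*$ has coefficients bounded uniformly in $N$ for $|\cdot|_N$. Each monomial of $v*w-v-w$ contains both $v$ and $w$.

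For a map $w$ from $X$ to a normed space, $\|w\|_{k,N}$ denotes the supremum over $x$ of the norms of the derivatives of order at most $k$ of $v\mapsto w(v\cdot x)$ at $v=0$, where $v$ is measured by $|\cdot|_N$. By the preceding remark, it also controls these derivatives on any ball of fixed radius for $|\cdot|_N$. For maps to $\g$, a superscript specifies the norm in the target. Thus in $\|w\|^N_{k,N'}$ the values are measured by $|\cdot|_N$, and $\|w\|^N=\sup_X|w|_N$.

From now on $N$ runs through the large powers of $2$, unless stated otherwise. We write $a_N\lesssim b_N$ if, for each $\eps>0$, we have $a_N\le N^\eps b_N$ for all large $N$. Hadamard's inequality $\|w\|_{C^j}\le C_k\|w\|_{C^0}^{1-j/k}\|w\|_{C^k}^{j/k}$ on the unit ball \cite[Appendix]{Ho} is uniform over all normed spaces of dimension $d$. Letting $k$ be large, it gives:
\begin{equation}\tag{H}\label{e:H}
\begin{gathered}
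\text{if $\sup|w_N|\lesssim N^{-\gamma}$ and $\|w_N\|_{k,N'}\lesssim1$ for every $k$,}\\
\text{then $\|w_N\|_{k,N'}\lesssim N^{-\gamma}$ for every $k$.}
\end{gathered}
\end{equation}
Here $N'$ is any function of $N$. The same holds if one only considers derivatives along $Z$.

\section{Proofs of Theorems \ref{t:B} and \ref{t:C}}\label{s:dioph}

In this section, $T$ is Diophantine and $h$ is a bi-Lipschitz conjugacy from $T$ to a smooth diffeomorphism $f$ of $M$. We embed $M$ in some $\R^\nu$.

Section \ref{ss:arith} draws two consequences from the arithmetic condition. Section \ref{ss:red} reduces the theorems to the smoothness of the action of $Z$ on $M$. In Section \ref{ss:approx}, this smoothness is deduced from two statements about approximations of $h$: they exist (Proposition \ref{p:exist}), and they can be improved (Proposition \ref{p:improve}). The second is proved in Sections \ref{ss:lin} and \ref{ss:improve}, the first in Sections \ref{ss:gen} and \ref{ss:exist}.

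\subsection{The arithmetic condition}\label{ss:arith}

\begin{lemma}\label{l:drift}
Suppose $r\ge2$. There are finitely many $V_i\in\g$ such that $z_i:=AV_i-V_i$ belongs to $\z$ and
$$\max_i|\eta(z_i)|\ge c|\eta|^{-\tau}\qquad\text{for all }\eta\in\Lambda^*\setminus\{0\}.$$
\end{lemma}

\begin{proof}
Take a rational basis $(V_i)$ of $\g_{r-1}$. Then $z_i=[a,V_i]+(B-I)V_i\in\z$. The map $[\,\cdot\,,V_i]:\g\to\z$ vanishes on $[\g,\g]$ by the Jacobi identity. It vanishes on $(B-I)\g$ because
$$[Bv,V_i]=[Bv,BV_i]=B[v,V_i]=[v,V_i].$$
So it is a rational map on $\g/\g_2=\R^\ell$. After multiplying the $V_i$ by an integer, we get $\eta(z_i)=\bk_i\cdot\alpha+b_i$, where $\alpha\in\R^\ell$ is the projection of $a$, $(\bk_i,b_i)\in\Z^\ell\times\Z$ and $|\bk_i|\le C|\eta|$. Since $\z=[\g,\g_{r-1}]+(B-I)\g_{r-1}$, some pair $(\bk_i,b_i)$ is nonzero. The Diophantine condition concludes.
\end{proof}

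The next lemma is a standard case of quantitative equidistribution (cf.\ \cite{GT}).

\begin{lemma}\label{l:equi}
There is $\kappa_0\in(0,1)$ such that, for every Lipschitz function $w$, every $x\in X$ and every integer $N\ge1$,
$$\Big|\frac1N\sum_{0\le n<N}w(T^nx)-\int w\Big|\le CN^{-\kappa_0}\|w\|_{\rm Lip}.$$
In particular, $T$ is minimal and ergodic.
\end{lemma}

\begin{proof}
By mollification, it suffices to obtain a bound $CN^{-c}\|w\|_{C^k}$ for some $k\geq1$. For $r=1$, this follows from the Fourier expansion of $w$.

Let $r\ge2$, and assume such a bound on $X/Z$. It takes care of $\bar w$. Suppose $w$ has mode $\eta\ne0$ and $\|w\|_{C^k}\le1$. Integrating the identity
$$\partial_{V_i}(w\circ T^n)=(\partial_{V_i}w)\circ T^n+2\pi i\,n\,\eta(z_i)\,w\circ T^n$$
against the complex conjugate of $w$, we get $|\langle w\circ T^n,w\rangle|\le C|\eta|^\tau/|n|$.

For $H\geq2$, the function $|\frac1H\sum_{0\le n<H}w\circ T^n|^2$ is $Z$-invariant. Its $C^k$ norm is at most $CH^{dk}$ and its integral at most $C|\eta|^\tau H^{-1}\log H$. By Cauchy--Schwarz and the bound on $X/Z$,
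$$\Big|\frac1N\sum_{0\le n<N}w(T^nx)\Big|^2\le C\Big(\frac{H^2}{N^2}+|\eta|^\tau\frac{\log H}H+H^{dk}N^{-c}\Big).$$
Take for $H$ a small power of $N$, and sum over $\eta$ at the cost of increasing $k$.
\end{proof}

\subsection{Reduction}\label{ss:red}

\begin{proposition}\label{p:central}
The action $\cZ:Z\times M\to M$, $\cZ(z,p)=h(z\cdot h^{-1}p)$, is smooth.
\end{proposition}

We also need the linear version of Theorem \ref{t:B}. It belongs to the theory of \cite{Ka,FF}; a proof is included in Section \ref{ss:lin}.

\begin{lemma}\label{l:cohom}
If $w:X\to\R$ is Lipschitz and $w\circ T-w$ is smooth, then $w$ is smooth.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:B}]
A smooth bi-Lipschitz homeomorphism is a diffeomorphism, so it suffices to prove that $h$ is smooth. We use induction on $r$. If $r=1$, then $Z$ acts simply transitively on $X$ and $h(z\cdot x_0)=\cZ(z,h(x_0))$ is smooth.

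Let $r\ge2$. By Proposition \ref{p:central}, $M\to M/Z$ is a smooth principal bundle and $f$ descends to a smooth diffeomorphism of its base. The induced conjugacy $X/Z\to M/Z$ is bi-Lipschitz for the quotients of $Z$-invariant metrics. By induction it is a smooth diffeomorphism.

Thus $h$ is a continuous isomorphism of smooth principal bundles over a smooth diffeomorphism. Such isomorphisms are the sections of a smooth fibre bundle, so $h$ is uniformly close to a smooth one, $h_1$. Then $h=h_1\circ[w]$, with $w:X\to\z$ Lipschitz and $Z$-invariant. The smooth map $h_1^{-1}fh_1$ sends $x$ to $(w(Tx)-w(x))\cdot Tx$. Hence $w\circ T-w$ is smooth, and Lemma \ref{l:cohom} shows that $w$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}]
The time-$s$ map has $B=I$ and $\alpha=s\omega$. The set of $s\in[1,2]$ with $\dist(s\,\bk\cdot\omega,\Z)<|\bk|^{-\tau-\ell-1}$ has measure $O(|\bk|^{-\ell-1})$. By Borel--Cantelli, the time-$s$ map is Diophantine for almost every $s\in[1,2]$. Apply Theorem \ref{t:B} to one of these maps.
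\end{proof}

\subsection{Regularity of $\cZ$ and approximations of $h$}\label{ss:approx}

An \emph{admissible family} consists of smooth diffeomorphisms $P_N:X\to M$ and continuous maps $u_N:X\to\g$ such that $h=P_N\circ[u_N]$ and:
\begin{itemize}
\item[(P1)] $\|u_N\|^N\lesssim N^{-\kappa_0}$;
\item[(P2)] $\max_{|n|\le N}\|f^nP_N\|_{k,N}\lesssim1$ for every $k$;
\item[(P3)] $\max_{-N\le n\le0}|\partial_v(f^nP_N)(x)|\ge c|v|_N$ for all $x$ and $v$.
\end{itemize}
The family has \emph{order} $\kappa$ if $\|\tilde u_N\|^N\lesssim N^{-\kappa}$. By (P1), every admissible family has order $\kappa_0$.

\begin{proposition}\label{p:exist}
There is an admissible family.
\end{proposition}

\begin{proposition}\label{p:improve}
Suppose $r\ge2$. There is $\delta>0$ such that, for every $\kappa\ge\kappa_0$, if some admissible family has order $\kappa$, then some admissible family has order $\kappa+\delta$.
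\end{proposition}

The first proposition already gives smoothness along the orbits of $Z$.

\begin{lemma}\label{l:leaf}
The maps $z\mapsto h(z\cdot x)$ are smooth, with derivatives bounded uniformly in $x$.
\end{lemma}

\begin{proof}
By (P1) and (P2), $\sup|h-P_N|\lesssim N^{-\kappa_0}$. By \eqref{e:H}, each derivative of $P_{2N}-P_N$ along $Z$ is $\lesssim N^{-\kappa_0}$. These bounds are summable over the powers of $2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:central}]
For $r=1$, Lemma \ref{l:leaf} shows that $h$ is a smooth diffeomorphism. Let $r\ge2$. By the two propositions, there are admissible families of arbitrarily large order $\kappa$. Set $\cZ_N(z,p)=P_N(z\cdot P_N^{-1}p)$. For $p=h(x)$,
$$\cZ(z,p)=P_N\big(u_N(z\cdot x)\cdot z\cdot x\big),\qquad \cZ_N(z,p)=P_N\big(u_N(x)\cdot z\cdot x\big).$$
Hence $\sup|\cZ-\cZ_N|\lesssim N^{-\kappa}$.

By (P2) and \eqref{e:growth}, the ordinary $C^k$ norm of $P_N$ is $\lesssim N^{dk}$. Since $f^n=hT^nh^{-1}$, we have $\|Df^n\|\le CN^d$ for $|n|\le N$, so (P3) gives $\|DP_N^{-1}\|\le CN^d$. Therefore $\|\cZ_N\|_{C^k}\lesssim N^{b}$, where $b$ depends only on $k$ and $d$. Take $\kappa>kb$. By Hadamard's inequality,
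$$\|\cZ_{2N}-\cZ_N\|_{C^{k-1}}\lesssim N^{b-\kappa/k},$$
which is summable. So $\cZ$ is $C^{k-1}$, and $k$ is arbitrary.
\end{proof}

\subsection{The linearized equation}\label{ss:lin}

Here $r\ge2$ and $N\ge1$ is any integer. For maps $w$ from $X$ to the complexification of $\g$, let
$$Uw=A^N(w\circ T^{-N}).$$
For real $w$, we have $[Uw]=T^N[w]T^{-N}$. The operator $U$ preserves each mode, and by \eqref{e:growth},
\begin{equation}\label{e:U}
\|U^jw\|^N_{k,N}\le C_k(1+|j|)^{d(k+1)}\|w\|^N_{k,N}.
\end{equation}
We construct an approximate left inverse of $I-U$. As in Katok's treatment of the skew-shift \cite{Ka}, we sum over the future or the past according to the sign of a frequency.

\begin{lemma}\label{l:green}
For each $\eta\ne0$ and each integer $t\ge2$, there are linear operators $\cG$ and $\cR$ on continuous maps of mode $\eta$ such that
$$I=\cG(I-U)+\cR$$
and, for all integers $1\le L\le t$:
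\begin{itemize}
\item[(a)] $\|\cG w\|^N_{k,N}\le C_k|\eta|^{k'}\|w\|^N_{k',N}$, where $k'$ depends only on $k$;
\item[(b)] $\|\cG w\|^N+\|\cR w\|^N\le Ct^{d+2}\|w\|^N$;
\item[(c)] $\|\cR w\|^N\le C(t/L)^d\log t\;\|w\|^{LN}$;
\item[(d)] $\|\cR w\|^N\le C_j\,t^{d+1}(L|\eta|^\tau/t)^j\|w\|^N_{j,LN}$ for every $j\ge2$.
\end{itemize}
The constants do not depend on $N$, $\eta$, $t$ or $L$.
\end{lemma}

\begin{proof}
Choose $i$ with $|\eta(z_i)|\ge c|\eta|^{-\tau}$ and put $V=-V_i/(N\eta(z_i))$. Then
$$|V|_{LN}\le CL|\eta|^\tau,\qquad A^{-N}V=V+\zeta,\quad\text{with }\zeta\in\z\text{ and }\eta(\zeta)=1.$$
Fix a smooth function $\varphi$ supported in $(-\frac12,\frac12)$ with $\varphi(0)=1$. For $m\in\Z$, define
$$E_mw(x)=\int\varphi(s)\,e^{-2\pi ims}\,w(sV\cdot x)\,ds .$$
These operators preserve the mode $\eta$ and have the following properties.

First, $(Uw)(sV\cdot x)=e^{2\pi is}A^Nw(sV\cdot T^{-N}x)$, so $E_mU=UE_{m-1}$.

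Second, $E_mw(x)$ is a Fourier coefficient of $s\mapsto\varphi(s)w(sV\cdot x)$. Hence $\sum_mE_mw=w$ when $w$ is $C^2$. By the $L^1$ bound on the Dirichlet kernel, a sum of at most $2t$ consecutive $E_m$ has norm at most $C\log t$ for each of the uniform norms.

Third, integration by parts in $s$ gives, for $m\ne0$,
\begin{equation}\label{e:Em}
\|E_mw\|^N\le C_j\big(L|\eta|^\tau/|m|\big)^j\|w\|^N_{j,LN}.
\end{equation}
For $|s|\le1$, the norm of $\Ad(sV)$ for $|\cdot|_N$ is at most $C|\eta|^{\tau d}$. So the same computation gives, for all $m$,
\begin{equation}\label{e:Emk}
\|E_mw\|^N_{k,N}\le C_{j,k}\,|\eta|^{\tau(dk+j)}(1+|m|)^{-j}\|w\|^N_{k+j,N}.
\end{equation}

Now let $E^-=\sum_{-t<m\le0}E_m$ and $E^+=\sum_{0<m<t}E_m$, and set
$$\cG=\sum_{0\le n<t}E^-U^n-\sum_{1\le n\le t}E^+U^{-n}.$$
The sums in $\cG(I-U)$ telescope, which leaves
$$\cR=\Big(I-\sum_{|m|<t}E_m\Big)+U^t\sum_{-2t<m\le-t}E_m+U^{-t}\sum_{t<m<2t}E_m .$$

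By the first property, $\cG$ is a signed sum of at most $2t^2$ terms $U^nE_m$ with $|n|\le t$. Together with \eqref{e:U} and the formula for $\cR$, this gives (b). Moreover, the pairs $(n,m)$ are distinct and satisfy $|n|\le|m|$. So (a) follows from \eqref{e:U} and \eqref{e:Emk} with $j=d(k+1)+3$. For (c), combine the second property with
$$|A^{\pm tN}v|_N\le|v|_{(t+1)N}\le C(t/L)^d|v|_{LN}.$$
Finally, on $C^2$ maps $\cR$ only involves the $E_m$ with $|m|\ge t$, so (d) follows from \eqref{e:U} and \eqref{e:Em}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:cohom}]
The case $r=1$ follows from Fourier series. For $r\ge2$, the function $\bar w$ is smooth by induction. Regard $w$ as taking values in a line of $\z$, and take $N=1$. Then $\rho=(I-U)w$ is smooth, and $w_\eta=\cG\rho_\eta+\cR w_\eta$ for each $\eta\neq0$.

Mollifying along the action of $G$, write $w_\eta=w'+w''$, both of mode $\eta$, with $\|w'\|_{C^j}\le C_jt^{j/2}$ and $\sup|w''|\le Ct^{-1/2}$. Apply (d) to $w'$ with $L=1$ and $j=2d+3$, and (c) to $w''$ with $L=t$. This shows that $\cR w_\eta\to0$ uniformly as $t\to\infty$. By (a) and Ascoli's theorem,
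$$\|w_\eta\|_{C^{k-1}}\le C_k|\eta|^{k'}\|\rho_\eta\|_{C^{k'}}.$$
The right-hand side is summable in $\eta$, for every $k$.
\end{proof}

\subsection{Control on $\tilde u_N$ (proof of Proposition \ref{p:improve})}\label{ss:improve}

Fix an admissible family of order $\kappa\ge\kappa_0$. Let $N'=N'(N)$ be a power of $2$ with $N\le N'\le N^2$. Since $[Uu_N]$ and $[u_{N'}]$ are homeomorphisms, there are unique maps $\theta,\theta':X\to\g$ with
\begin{equation}\label{e:theta}
u_N=\theta\bullet Uu_N,\qquad u_N=\theta'\bullet u_{N'}.
\end{equation}
By (P1), both are $\lesssim N^{-\kappa_0}$ for $\|\cdot\|^N$. We first show that they are smooth, and then linearize \eqref{e:theta}.

\begin{lemma}\label{l:trans}
For every $k$, $\|\theta\|^N_{k,N}\lesssim1$ and $\|\theta'\|^N_{k,N'}\lesssim1$. Moreover, $u_N$ is smooth along $Z$, and each of its derivatives along $Z$ is $\lesssim1$ for $\|\cdot\|^N$.
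\end{lemma}

\begin{proof}
For $|v|_N\le1$, let $\Psi(v)=(f^nP_N(v\cdot x))_{-N\le n\le0}$, with the maximum norm in the target. By (P2) its derivatives are $\lesssim1$, and by (P3), $|D\Psi(v)v'|\ge c|v'|_N$.

Let $\gamma$ be a continuous germ at the origin of a finite-dimensional normed space, with values in the open unit ball of $|\cdot|_N$. Suppose that $\Psi\circ\gamma$ is smooth, with each derivative $\lesssim1$. Then $\gamma$ is smooth, because $P_N$ is a diffeomorphism. By the chain rule, $D\Psi\,D^k\gamma$ equals $D^k(\Psi\circ\gamma)$ plus terms involving only lower derivatives of $\gamma$. By induction on $k$, each derivative of $\gamma$ is $\lesssim1$.

From $h=P_N[u_N]$ and $fh=hT$, we get $[\theta]=P_N^{-1}f^NP_NT^{-N}$ and $[\theta']=P_N^{-1}P_{N'}$. We apply the observation to three germs:
$$\begin{array}{lll}
\gamma & \text{source} & n\text{-th component of }\Psi\circ\gamma\\[3pt]
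\theta(v\cdot x)*v & (\g,|\cdot|_N) & f^{n+N}P_N(A^{-N}v\cdot T^{-N}x)\\
\theta'(v\cdot x)*v & (\g,|\cdot|_{N'}) & f^nP_{N'}(v\cdot x)\\
u_N(z\cdot x)+z\quad & (\z,|\cdot|)\quad & h(z\cdot T^nx).
\end{array}$$
The last column has the required bounds, by (P2) and Lemma \ref{l:leaf}.
\end{proof}

\begin{lemma}\label{l:quad}
Consider maps $w,w',\vartheta:X\to\g$, depending on $N$, with $w'=\vartheta\bullet w$. Let $N''\ge N$. Assume that $\|\vartheta\|^N_{k,N''}\lesssim1$ for every $k$, and that
$$\|\vartheta\|^N+\|w\|^{N''}\lesssim N^{-\kappa_0},\qquad \|\tilde w\|^{N''}+\|\tilde w'\|^N\lesssim N^{-\kappa}.$$
Then $\|\tilde\vartheta\|^N_{k,N''}\lesssim N^{-\kappa}$ for every $k$, and $\|\tilde w'-\tilde w-\tilde\vartheta\|^N\lesssim N^{-\kappa-\kappa_0}$.
\end{lemma}

\begin{proof}
By \eqref{e:H}, $\|\vartheta\|^N_{1,N''}\lesssim N^{-\kappa_0}$. Let $\beta(\vartheta,w)=\vartheta\bullet w-\vartheta-w$. It is the sum of $\vartheta\circ[w]-\vartheta$ and of brackets containing both $\vartheta\circ[w]$ and $w$. Hence
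\begin{align*}
\|\beta(\vartheta,w)-\beta(\bar\vartheta,w)\|^N&\le C\|\tilde\vartheta\|^N_{1,N''}\|w\|^{N''},\\
\|\beta(\bar\vartheta,w)-\beta(\bar\vartheta,\bar w)\|^N&\le C\|\vartheta\|^N_{1,N''}\|\tilde w\|^{N''}.
\end{align*}
Since $\z$ is central, $\beta(\bar\vartheta,\bar w)$ is $Z$-invariant. Therefore
\begin{equation}\label{e:quad}
\|\tilde w'-\tilde w-\tilde\vartheta\|^N\lesssim N^{-\kappa_0}\big(\|\tilde\vartheta\|^N_{1,N''}+N^{-\kappa}\big).
\end{equation}
Suppose $\|\tilde\vartheta\|^N\lesssim N^{-\gamma}$, which holds for $\gamma=\kappa_0$. By \eqref{e:H} and \eqref{e:quad}, it then holds with $\gamma$ replaced by $\min(\kappa,\gamma+\kappa_0)$. After finitely many steps we reach $\gamma=\kappa$. Both conclusions now follow from \eqref{e:H} and \eqref{e:quad}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:improve}]
Let $\sigma=\kappa_0/(4d+8)$, let $L$ be the power of $2$ in $[N^\sigma,2N^\sigma)$, and set
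$$N'=LN,\qquad t=\lceil L^{1+\kappa_0/(2d)}\rceil .$$
Then $t^{d+2}\le CN^{\kappa_0/2}$ and $(t/L)^d\le CL^{\kappa_0/2}$, while $t/L$ exceeds a fixed positive power of $N$.

Apply Lemma \ref{l:quad} to the two equations \eqref{e:theta}, with $N''=N$ and $N''=N'$ respectively. This gives
$$(I-U)\tilde u_N=\tilde\theta+\Delta,\qquad \tilde u_N=\tilde u_{N'}+\tilde\theta'+\Delta',$$
where, for every $k$,
$$\|\tilde\theta\|^N_{k,N}+\|\tilde\theta'\|^N_{k,N'}\lesssim N^{-\kappa},\qquad \|\Delta\|^N+\|\Delta'\|^N\lesssim N^{-\kappa-\kappa_0}.$$
By hypothesis, we also have $\|\tilde u_{N'}\|^{N'}\lesssim(LN)^{-\kappa}$. By Lemma \ref{l:trans} (at times $N$ and $N'$) and \eqref{e:H}, these five bounds persist after any number of derivatives along $Z$. So the components of mode $\eta$ satisfy them with an extra factor $|\eta|^{-j}$, for any fixed $j$ and uniformly in $\eta$. This justifies the sums over $\eta$ below.

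For $\eta\ne0$, Lemma \ref{l:green} gives
$$(u_N)_\eta=\cG\theta_\eta+\big(\cG\Delta_\eta+\cR\Delta'_\eta\big)+\cR(u_{N'})_\eta+\cR\theta'_\eta .$$
Sum over $\eta\neq0$ and consider the four terms in turn.
\begin{itemize}
\item By (a), $S_N:=\operatorname{Re}\sum_{\eta\ne0}\cG\theta_\eta$ satisfies $\|S_N\|^N_{k,N}\lesssim N^{-\kappa}$ for every $k$.
\item By (b), the second sum is $\lesssim N^{-\kappa-\kappa_0/2}$ for $\|\cdot\|^N$.
\item By (c), the third is $\lesssim L^{\kappa_0/2}(LN)^{-\kappa}\le N^{-\kappa}L^{-\kappa_0/2}$.
\item By (d) with $j$ large, the fourth decays faster than any power of $N$.
\end{itemize}
Hence $\|\tilde u_N-S_N\|^N\lesssim N^{-\kappa-\delta}$, with $\delta=\sigma\kappa_0/2$.

In the charts $v\mapsto v\cdot x$ with the norm $|\cdot|_N$, the map $[-S_N]$ tends to the identity in every $C^k$ norm. For large $N$ it is a local diffeomorphism homotopic to the identity, hence a diffeomorphism. Its inverse tends to the identity in the same sense. Set
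$$P_N^+=P_N\circ[-S_N]^{-1},\qquad u_N^+=(-S_N)\bullet u_N .$$
Then $h=P_N^+\circ[u_N^+]$, and (P1)--(P3) still hold. Finally,
$$\|u_N^+-(u_N-S_N)\|^N\le C\|S_N\|^N_{1,N}\|u_N\|^N\lesssim N^{-\kappa-\kappa_0}.$$
So $u_N^+$ differs from the $Z$-invariant map $\bar u_N$ by a term $\lesssim N^{-\kappa-\delta}$. The new family has order $\kappa+\delta$.
\end{proof}

\subsection{General estimates}\label{ss:gen}

This section only uses that $T$ is minimal and ergodic. Consider the embedding
$$J_N:M\to(\R^\nu)^{2N+1},\qquad J_N(p)=(f^np)_{|n|\le N}.$$
Let $\cT_p$ be the tangent space to $J_N(M)$ at $J_N(p)$, and $\Pi_p$ the orthogonal projection onto $\cT_p$. Near $J_N(p)$, the submanifold $J_N(M)$ is parametrized by the germ $Y_p$ defined near $0\in\cT_p$ by
$$Y_p(0)=J_N(p),\qquad \Pi_p\big(Y_p(\xi)-J_N(p)\big)=\xi .$$
Note that $DY_p(0)$ is the inclusion of $\cT_p$, and that $\Pi_pD^jY_p=0$ for $j\ge2$. We measure all vectors, in the source as in the target, by $|\ba|_\infty=\max_n|a_n|$. Let
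$$\mu_j(N)=\sup_{p\in M}\|D^jY_p(0)\|.$$
The central estimate is the following.

\begin{proposition}\label{p:jets}
For every $j\ge2$, $\mu_j(N)\lesssim1$.
\end{proposition}

We begin with first-order information. The proof of (ii) below adapts the minimal set argument of Gottschalk and Hedlund \cite{GH}.

\begin{lemma}\label{l:frames}
\emph{(i)} For each $p\in M$ there are isomorphisms $F_n:\g\to T_{f^np}M$, $n\in\Z$, with $\|F_n^{\pm1}\|\le C$ and $Df^n(p)F_0=F_nA^n$.

\emph{(ii)} For every $\eps>0$, every sufficiently small $\rho>0$ and every $x\in X$, there is a linear map $\cL:\g\to\R^\nu$ such that $|h(v\cdot x)-h(x)-\cL v|\le\eps\rho$ for $|v|\le\rho$.
\end{lemma}

\begin{proof}
Consider the pairs $(x,F)$, where $F:\g\to T_{h(x)}M$ is an isomorphism, and the map
$$\hat T(x,F)=(Tx,\;Df\circ F\circ A^{-1}).$$
The differential $Dh(x):v\mapsto\partial_vh(x)$ exists almost everywhere, and it is uniformly bounded together with its inverse. Its graph is $\hat T$-invariant. The closure $\Omega$ of this graph is a compact invariant set which projects onto $X$. This proves (i).

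Let $\mathcal C$ be the centralizer of $A$ in $GL(\g)$. It acts on the pairs on the right and commutes with $\hat T$. If $(x,F)$ and $(x,F')$ lie in $\Omega$, then $A^nF^{-1}F'A^{-n}$ is bounded and polynomial in $n$, hence constant. So $F^{-1}F'\in\mathcal C$.

Let $\Omega_0\subset\Omega$ be a minimal set. It projects onto $X$, as $T$ is minimal. Its translates under $\mathcal C$ are minimal, hence equal or disjoint. Therefore its stabilizer $K\subset\mathcal C$ is compact, and each fibre of $\Omega_0$ is a single $K$-orbit. For $(x,F)\in\Omega_0$, the coset $KF^{-1}Dh(x)\in K\backslash\mathcal C$ is a measurable $T$-invariant function of $x$. By ergodicity it is almost everywhere constant. Replacing $\Omega_0$ by a translate and $K$ by a conjugate, we may assume that $(x,Dh(x))\in\Omega_0$ almost everywhere.

Choose a $K$-invariant inner product on $\g$. It defines a Riemannian metric on $X$, through the vector fields $\partial_v$. It also defines one on $M$, through the frames of $\Omega_0$. The latter is continuous because $\Omega_0$ is compact. For these metrics, the differentials of the Lipschitz maps $h$ and $h^{-1}$ are isometric almost everywhere. So both maps are $1$-Lipschitz, and $h$ preserves distances.

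Now let $x_i\to x$ and $\rho_i\to0$. A subsequence of the maps $v\mapsto(h(\rho_iv\cdot x_i)-h(x_i))/\rho_i$ converges locally uniformly. The limit is a distance-preserving map between the Euclidean spaces $\g$ and $T_{h(x)}M$ which fixes $0$. It is therefore linear. This proves (ii), by contradiction.
\end{proof}

By (i), $\cT_p=\{(F_nA^nv)_{|n|\le N}:v\in\g\}$. By \eqref{e:window}, the norm $|\cdot|_\infty$ is uniformly equivalent on $\cT_p$ to the quadratic mean of the components. Consequently,
\begin{equation}\label{e:proj}
|\Pi_p\ba|_\infty\le C|\ba|_\infty\qquad\text{for all }\ba.
\end{equation}

\begin{lemma}\label{l:chart}
Let $k\ge3$ and $\lambda\ge1$. Suppose that $\mu_j(N)\le\lambda^{j-1}$ for $2\le j\le k$.

\emph{(i)} The germ $Y_p$ extends to the ball of radius $\rho=c_k/\lambda$, with $\|D^jY_p\|\le C_k\lambda^{j-1}$ for $1\le j\le k$. If $p=h(y)$, then on this ball $Y_p(\xi)=J_Nh(w(\xi)\cdot y)$, where $w$ is continuous and $|w(\xi)|_N\asymp|\xi|_\infty$.

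\emph{(ii)} For each $\eps>0$ there is $\lambda_*$, independent of $N$, such that if $\lambda\ge\lambda_*$, then $\mu_j(N)\le\eps\lambda^{j-1}$ for $2\le j<k$.
\end{lemma}

\begin{proof}
(i) The map $Y_p$ is a local inverse of a projection restricted to a compact submanifold. It can be continued over growing balls as long as $\|DY_p\|\le2$. Near a point where $Y_p(\xi_0)=J_N(q)$, write $Y_p=Y_q\circ\psi$, with $\psi=\Pi_q(Y_p-J_N(q))$. By \eqref{e:proj}, $\|D\psi\|\le C$. Also, $\psi$ is the inverse of $\Pi_p(Y_q-J_N(p))$, whose $j$-th derivative at $0$ has norm at most $C\lambda^{j-1}$. Hence the $j$-th derivatives of $\psi$ and of $Y_p$ at $\xi_0$ are at most $C_k\lambda^{j-1}$. The case $j=2$ shows that $\|DY_p\|<2$ persists up to radius $c_k/\lambda$.

Let $w$ be the continuous lift with $w(0)=0$. We have $J_Nh(w\cdot y)=(h(A^nw\cdot T^ny))_n$ and $h$ is bi-Lipschitz. So $|J_Nh(w\cdot y)-J_N(p)|_\infty\asymp|w|_N$ as long as $|w|_N$ is below a fixed threshold. On the other hand, $|Y_p(\xi)-J_N(p)|_\infty\asymp|\xi|_\infty$. If $c_k$ is small, continuity shows that the threshold is never reached.

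(ii) Below, $o(\rho)$ refers to $\rho\to0$, uniformly in $N$ and $p$. Apply Lemma \ref{l:frames}(ii) at each point $T^ny$, with radius $C\rho$. We obtain a linear map $\cL$, of norm at most $C$ from $|\cdot|_N$ to $|\cdot|_\infty$, such that
$$Y_p(\xi)=J_N(p)+\cL w(\xi)+o(\rho)\qquad\text{for }|\xi|_\infty\le\rho .$$
Projecting gives $\xi=\Pi_p\cL w(\xi)+o(\rho)$. So the image under $\Pi_p\cL$ of the ball of radius $C\rho$ comes within $o(\rho)$ of every point of the ball of radius $\rho$. Since $\dim\g=\dim\cT_p$, the map $\Pi_p\cL$ is invertible, with uniformly bounded inverse. Thus $w(\xi)=(\Pi_p\cL)^{-1}\xi+o(\rho)$, and $Y_p$ differs from an affine map by $o(\rho)$.

After subtracting this affine map, $\xi\mapsto Y_p(\rho\xi)/\rho$ is $o(1)$ in $C^0$ and bounded in $C^k$ on the unit ball. By Hadamard's inequality it is $o(1)$ in $C^{k-1}$, which is the claim.
\end{proof}

In the next lemma, the important point is that the exponent of $L$ does not depend on $k$.

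\begin{lemma}\label{l:rec}
Let $L\ge2$ be an integer, and suppose that $\mu_j(LN)\le\lambda^{j-1}$ for $2\le j\le k$. Then
$$\mu_k(LN)\le C_kL^{d+1}\sum_{j=2}^k\mu_j(N)\lambda^{k-j},$$
where $C_k$ does not depend on $L$, $N$ or $\lambda$.
\end{lemma}

\begin{proof}
Let $Y'$ and $\Pi'$ be the parametrization and the projection at $p$ for the time $LN$. Let $\ba=(a_m)_{|m|\le LN}$ be the value of $D^kY'(0)$ on $k$ unit vectors. Then $\Pi'\ba=0$.

For $|i|<L$, restrict $Y'$ to the window of indices $[iN-N,iN+N]$. The restriction takes values in $J_N(M)$, so it equals $Y_q\circ\psi$, with $q=f^{iN}p$. Up to a constant, $\psi$ is the image of the restriction under $\Pi_q$. By \eqref{e:proj}, $\|D^j\psi(0)\|\le C\lambda^{j-1}$ for $1\le j\le k$.

By Fa\`a di Bruno's formula, $D^k(Y_q\circ\psi)(0)$ is the sum of $D^k\psi(0)$, which takes values in $\cT_q$, and of terms of total norm at most
$$E:=C_k\sum_{j=2}^k\mu_j(N)\lambda^{k-j}.$$
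So there is $v_i\in\g$ with
$$|a_{iN+n}-F_{iN+n}A^nv_i|\le E\qquad\text{for }|n|\le N.$$

Comparing consecutive windows on their overlap gives $|A^n(v_{i+1}-A^Nv_i)|\le CE$ for $-N\le n\le0$. By \eqref{e:window}, $|v_{i+1}-A^Nv_i|_N\le CE$. Summing these errors with \eqref{e:growth}, we get $|v_i-A^{iN}v_0|_N\le CL^{d+1}E$. Thus $\ba$ is within $CL^{d+1}E$ of the tangent vector $\mathbf b=(F_mA^mv_0)_{|m|\le LN}$. Since $\ba=(I-\Pi')(\ba-\mathbf b)$, the lemma follows from \eqref{e:proj}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:jets}]
Fix $k\ge3$, and let $C_k\ge1$ be the constant of Lemma \ref{l:rec}. Choose a power of two $L\ge2C_k$, then $\eps$ with $kC_kL^{d+1}\eps\le\frac12$, and then $\lambda_*\ge1$ as in Lemma \ref{l:chart}(ii). Set
$$\lambda(N)=\max\Big(\lambda_*,\ \max_{2\le j\le k}\mu_j(N)^{1/(j-1)}\Big).$$
We claim that $\lambda(LN)^{k-1}\le L^{d+2}\lambda(N)^{k-1}$.

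We may assume that $\lambda:=\lambda(LN)>\lambda(N)$. Lemma \ref{l:chart}(ii) applies with this $\lambda$ at both times $N$ and $LN$. Hence $\mu_j(N)$ and $\mu_j(LN)$ are at most $\eps\lambda^{j-1}$ for $2\le j<k$. In particular, the maximum defining $\lambda(LN)$ is attained at $j=k$. Lemma \ref{l:rec} now gives
$$\lambda^{k-1}=\mu_k(LN)\le C_kL^{d+1}\lambda(N)^{k-1}+\tfrac12\lambda^{k-1},$$
which proves the claim.

Iterating the claim, we find $\lambda(N)^{k-1}\le C'_kN^{d+2}$ for all powers of two $N$. So
$$\mu_j(N)\le C''_kN^{(d+2)(j-1)/(k-1)}\qquad\text{for }2\le j\le k.$$
For fixed $j$, the exponent tends to $0$ as $k\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{p:exist}}\label{ss:exist}

\paragraph{Least squares.} For $\ba\in\g^{2N+1}$, let $\Phi_N\ba$ be the vector $v$ minimizing $\sum_{|n|\le N}|a_n-A^nv|^2$. The map $\Phi_N$ is linear and sends $(A^nv)_n$ to $v$. The minimizer satisfies $\sum|A^nv|^2=\sum\langle a_n,A^nv\rangle$. The polynomial $n\mapsto A^nv$ has total variation at most $C|v|_N$ on the integers of $[-N,N]$. Summation by parts and \eqref{e:window} therefore give
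\begin{equation}\label{e:fit}
|\Phi_N\ba|_N\le\frac CN\max_{|m|\le N}\Big|\sum_{n=-N}^ma_n\Big|\le C'|\ba|_\infty .
\end{equation}
Define
$$\Xi(\ba,v)=\Phi_N\big((a_n*(-A^nv))_n\big).$$
This polynomial map has uniformly bounded coefficients. On the unit ball of $|\cdot|_N$, the map $v\mapsto v+\Xi(\ba,v)$ has $C^1$ norm $O(|\ba|_\infty)$. So if $|\ba|_\infty$ is below a fixed threshold, the equation $\Xi(\ba,v)=0$ has a unique solution $v=\Sigma_N(\ba)$ in this ball. Moreover,
$$|\Sigma_N(\ba)|_N\le2|\Phi_N\ba|_N,$$
and each derivative of $\Sigma_N$ is bounded uniformly in $N$.

\paragraph{Definition of $u_N$.} Approximate $h^{-1}$ uniformly by a smooth map $g:M\to X$, not necessarily invertible. Then $gh=[u]$, with $u$ Lipschitz and $\sup|u|$ as small as we wish. The equation $\int b*u=0$ has a solution $b\in\g$ of size $O(\sup|u|)$, by the contraction principle. Replacing $g$ by $b\cdot g$, we may assume that $\int u=0$. We fix such a $g$, with $\sup|u|$ less than half the above threshold, and set
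$$u_N(y)=\Sigma_N\big((u(T^ny))_{|n|\le N}\big),\qquad Q_N=[u_N]\circ h^{-1}.$$
By \eqref{e:fit} and Lemma \ref{l:equi}, $\|u_N\|^N\le CN^{-\kappa_0}$. This is (P1).

\paragraph{Estimates on $Q_N$.} Fix $p=h(y)$ and $x=Q_N(p)$. By Proposition \ref{p:jets} and Lemma \ref{l:chart}(i), for large $N$ the map $Y_p$ is defined on the ball $|\xi|_\infty\le N^{-\kappa_0/2}$, and each of its derivatives is $\lesssim1$ there. Let $y'=w(\xi)\cdot y$, so that $Y_p(\xi)=J_Nh(y')$. Then
\begin{align*}
g(f^nh(y'))&=a_n(\xi)\cdot T^nx, & a_n(\xi)&=u(T^ny')*A^nw(\xi)*(-A^nu_N(y)),\\
Q_N(h(y'))&=v(\xi)\cdot x, & v(\xi)&=u_N(y')*w(\xi)*(-u_N(y)).
\end{align*}
For large $N$, $|\ba(\xi)|_\infty$ is below the threshold. Since $a_n$ is the $n$-th component of $Y_p$ composed with $g$ and read in a chart, each derivative of $\ba$ is $\lesssim1$. Next,
$$a_n(\xi)*(-A^nv(\xi))=u(T^ny')*(-A^nu_N(y')),$$
so $v(\xi)=\Sigma_N(\ba(\xi))$. Hence $Q_N$ is smooth, and each derivative of $\xi\mapsto v(\xi)$ is $\lesssim1$, with values measured by $|\cdot|_N$.

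Now take $|\xi|_\infty=N^{-\kappa_0/2}$. We have $|w(\xi)|_N\asymp|\xi|_\infty$ and $|v(\xi)-w(\xi)|_N\le CN^{-\kappa_0}$. Taylor's formula gives $|v(\xi)-Dv(0)\xi|_N\lesssim N^{-\kappa_0}$. Thus, for large $N$,
\begin{equation}\label{e:nondeg}
|Dv(0)\xi|_N\asymp|\xi|_\infty,
\end{equation}
and by linearity this holds for all $\xi\in\cT_p$. So $Q_N$ is a local diffeomorphism, hence a covering map. Being homotopic to the homeomorphism $h^{-1}$, it is a diffeomorphism.

\paragraph{Conclusion.} Let $P_N=Q_N^{-1}$, so that $h=P_N\circ[u_N]$. The germ $v\mapsto J_NP_N(v\cdot x)$ is $Y_p$ composed with the inverse of $\xi\mapsto v(\xi)$. By \eqref{e:nondeg} and the bounds above, each of its derivatives at $0$ is $\lesssim1$. This is (P2). Its differential sends $v$ to a vector of $\cT_p$ whose norm is comparable to $|v|_N$. By Lemma \ref{l:frames}(i) and \eqref{e:window}, the norm of a vector of $\cT_p$ is comparable to the maximum of its components with $-N\le n\le0$. This gives (P3). \qed

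\section{Proof of Theorem \ref{t:A}}\label{s:liouv}

We use successive conjugations, as in \cite{AK}. Let $\pi_X:X\to\T^\ell$ be the projection, through which we regard functions on $\T^\ell$ as functions on $X$. Fix $z\in\z\setminus\{0\}$, and let $z'\in\R^\ell$ be its projection, which vanishes unless $r=1$.

Since $T$ is not Diophantine, there is a sequence of integer vectors $\bk$, with $|\bk|\to\infty$, along which $\dist(\bk\cdot\alpha,\Z)$ decays faster than any power of $|\bk|$. All limits in $\bk$ are taken along this sequence. Set
$$w_\bk=|\bk|^{-q-1}\sin(2\pi\,\bk\cdot\pi_X),\qquad g_\bk=[w_\bk z].$$
The maps $g_\bk$ tend to the identity in $C^q$. For large $\bk$ they are diffeomorphisms, and each $C^j$ norm of $g_\bk^{-1}$ grows at most polynomially in $|\bk|$. Since
$$g_\bk Tg_\bk^{-1}(x)=\big((w_\bk\circ T-w_\bk)(g_\bk^{-1}x)\,z\big)\cdot Tx,$$
the maps $g_\bk Tg_\bk^{-1}$ tend to $T$ in $C^\infty$.

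Suppose that $[\phi z]$ is a diffeomorphism, with $\phi\in C^\infty(\T^\ell)$. Then $[\phi z]\circ g_\bk=[\phi_\bk z]$, where
$$\phi_\bk=w_\bk+\phi(\,\cdot+w_\bk z')=\phi+(1+\partial_{z'}\phi)\,w_\bk+O(|\bk|^{-2q-2}).$$
We have $\phi_\bk\to\phi$ in $C^q$, and $[\phi_\bk z]T[\phi_\bk z]^{-1}\to[\phi z]T[\phi z]^{-1}$ in $C^\infty$. As $\phi$ is smooth and $\partial_{z'}\phi$ has mean zero, the Fourier coefficient of $\phi_\bk$ at $\bk$ satisfies $|\bk|^{q+1}|\widehat{\phi_\bk}(\bk)|\to\frac12$.

Fix a small $\eps>0$. Starting from $\phi^0=0$, define $\phi^n=(\phi^{n-1})_{\bk_n}$ and $f_n=[\phi^nz]T[\phi^nz]^{-1}$. At each step, choose $|\bk_n|\ge n$ so large that:
\begin{itemize}
\item $\|\phi^n-\phi^{n-1}\|_{C^q}\le2^{-n}\eps$;
\item the $C^n$ distance between $f_n$ and $f_{n-1}$ is at most $2^{-n}$;
\item $|\bk_j|^{q+1}|\widehat{\phi^n}(\bk_j)|>\frac14$ for all $j\le n$.
\end{itemize}
The functions $\phi^n$ converge in $C^q$ to some $\phi$. The map $h=[\phi z]$ is a $C^q$ diffeomorphism, since it is $C^1$-close to the identity. The map $hTh^{-1}=\lim f_n$ is smooth. Finally, $|\bk_n|^{q+1}|\widehat\phi(\bk_n)|\ge\frac14$ for all $n$. By the Riemann--Lebesgue lemma, $\phi$ is not $C^{q+1}$, and neither is $h$. \qed

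\end{document}
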